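\documentclass[a4paper,11pt,reqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\wt}{wt}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Poi}{\mathsf{P}}
\newcommand{\Mar}{\mathsf{M}}
\newcommand{\qrst}{q{\rm RS}t}
\numberwithin{equation}{section}

\title{A variational principle and an asymptotic hook-length formula for Macdonald polynomials}
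\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential growth rate of the skew Macdonald polynomial $P_{\la/\mu}(x_1,\ldots,x_N;q,t)$ when $q,t\in[0,1)$ are fixed and $\la$, $\mu$, $N$ grow on a common scale, for arbitrary limiting shapes. The rate is the maximum of an entropy integral. We compute the entropy exactly in terms of a Markov chain on the circle; for $q=t$ it is the entropy of lozenge tilings. It follows that Macdonald-weighted tableaux of any skew shape satisfy a large deviation principle whose rate function is explicit and has a unique zero. We also obtain an asymptotic hook-length formula for Macdonald-weighted standard tableaux. This gives, to exponential order, the probability that the $(q,t)$-Robinson--Schensted correspondence sends a random permutation to a prescribed shape. The proof bounds the norm of the $(q,t)$-up operator using two torus inner products, and shows with the Cauchy identity that the bound is sharp.
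\end{abstract}

\tableofcontents

\section{Introduction}

Under the Robinson--Schensted correspondence, a uniformly random permutation of $n$ letters has shape $\la$ with probability $f_\la^2/n!$, where $f_\la$ counts standard Young tableaux. Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK} used the hook-length formula to evaluate this probability to exponential order, and much of the asymptotic theory of Young diagrams rests on the resulting \emph{hook integral}. Skew shapes have no product formula. For them, the basic tool is the variational principle of Cohn, Kenyon, and Propp \cite{CKP}: the logarithm of the number of semistandard tableaux of a large skew shape is asymptotic to the maximum of an explicit entropy integral. Versions for standard tableaux were given in \cite{MPT,Sun}.

In Macdonald theory \cite{Mac}, a tableau $T$ is counted with a weight $\psi_T(q,t)$. The probabilistic correspondence $\qrst$ of Aigner and Frieden \cite{AF} sends a uniformly random permutation to the shape $\la$ with probability
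\begin{equation}\label{eq_plancherel}
\mathbb{M}_n(\la)=\frac{(1-q)^n}{(1-t)^n}\,\frac{b_\la\, f_\la(q,t)^2}{n!}.
\end{equation}
Here $f_\la(q,t)$ is the total weight of the standard tableaux of shape $\la$, and $b_\la$ is an explicit product. For $q\ne t$, the sum $f_\la(q,t)$ does not factor. It is therefore natural to ask what replaces the hook integral, and, more generally, how large a Macdonald polynomial is. The same weights define the Macdonald processes of Borodin and Corwin \cite{BC}.

The closest earlier work concerns the regime in which $q$ and $t$ tend to $1$ as the shapes grow. There Guionnet and Huang \cite{GH} proved a variational principle for skew Jack and Macdonald polynomials, and Ahn \cite{Ahn} analyzed Macdonald plane partitions. In that regime the answers are rescalings of the classical ones. For fixed parameters, there are limit theorems for extreme rows and columns \cite{BC,Bor,Dim}, and for random diagrams whose rows grow linearly with their size \cite{Gor}. We know of no formula in the literature for the growth rate of $P_{\la/\mu}$ at fixed $q\ne t$, even in the Hall--Littlewood or $q$-Whittaker case.

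In this paper, we find this growth rate for all $q,t\in[0,1)$. Consider the Markov chain on the circle whose step is distributed according to the Poisson kernel of radius $q$ if the current point lies in the arc $|\theta|\le\phi$, and of radius $t$ otherwise. Let $\rho_\phi(\theta)\,d\theta/2\pi$ be its stationary distribution. Given $0\le v\le u\le1$, choose $\phi$ so that the arc has stationary mass $u$, and set
\begin{equation}\label{eq_intro_sigma}
\sigma(u,v)=\inf_{g\in\R}\left(\int_{-\phi}^{\phi}\log\left|1+e^{g+i\theta}\right|\rho_\phi(\theta)\,\frac{d\theta}{2\pi}-gv\right).
\end{equation}
Suppose that $\la$ and $\mu$ converge after rescaling by $L$, and that $x_k\approx e^{\gamma(k/L)}$. Our main result (Theorem \ref{thm_main}) says that, unless the polynomial vanishes,
\begin{equation}\label{eq_intro_main}
\frac1{L^2}\log P_{\la/\mu}(x_1,\ldots,x_L;q,t)\longrightarrow\max_h\iint\big(\sigma(h_y,h_\tau)+\gamma(\tau)h_\tau\big)\,dy\,d\tau,
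\end{equation}
where $h$ ranges over the surfaces joining the two limiting shapes. The maximizer is unique, and the same functional governs the large deviations of a random tableau of shape $\la/\mu$ (Theorem \ref{thm_ldp}). The entropy vanishes on the boundary of its domain and solves the Monge--Amp\`ere equation
\begin{equation}\label{eq_MA}
\sigma_{uu}\sigma_{vv}-\sigma_{uv}^2=\frac{\pi^2}{\rho_\phi(\phi)^4}.
\end{equation}
For dimer models the right-hand side is $\pi^2$ \cite{KOS}. Here it is constant only if $q=t$.

For standard tableaux the entropy takes the simpler form
\[
v\log\frac{eJ(u)}{v},\qquad\text{where}\quad J(u)=\int_{-\phi}^{\phi}\cos\theta\,\rho_\phi(\theta)\,\frac{d\theta}{2\pi}.
\]
This yields an asymptotic hook-length formula for $f_{\la/\mu}(q,t)$ (Theorem \ref{thm_standard}), and hence the analogue of the hook integral for $\qrst$ (Corollary \ref{cor_qrst}).

\subsection{Methods}

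We view a tableau as a family of non-intersecting paths, so that $\psi_T$ becomes an interaction between the paths which decays exponentially with distance. It is known in great generality that such a model obeys a variational principle with \emph{some} entropy \cite{LT,She}. The cutting and pasting arguments that we need are adapted from \cite{CKP} and these works. The difficulty is to compute the entropy. For interacting models this is usually approached by the Bethe ansatz, as for the five-vertex model \cite{GKW} and, recently, alternating sign matrices \cite{BO}.

We do not diagonalize any transfer matrix. Instead, we estimate the norm of the $(q,t)$-up operator, which adds a horizontal strip, on the span of the partitions with at most $M$ columns and $N$ rows. This operator is multiplication by a symmetric function. Because there are at most $N$ rows, the norm of any multiplication operator is controlled by a supremum over an $N$-dimensional torus. Because there are at most $M$ columns, Macdonald's duality gives a second bound, by a supremum over an $M$-dimensional torus. Neither bound is sharp. The main idea of the paper is to factor the up operator into two multiplication operators, and to apply one bound to each factor. A suitable factorization shows that the entropy is at most \eqref{eq_intro_sigma}.

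For the reverse inequality, we evaluate the Cauchy identity at a geometric progression, as in Vuleti\'c's enumeration of weighted plane partitions \cite{Vul}. The Wulff construction, used for ordinary plane partitions in \cite{CK}, bounds this sum by an integral of the Legendre transform of the entropy. For \eqref{eq_intro_sigma}, the integral agrees exactly with the product side of the Cauchy identity. Thus the true entropy cannot be smaller.

The integral equation for $\rho_\phi$ is of Lieb--Liniger type \cite{LL}, and it is the equation that Sutherland's asymptotic Bethe ansatz \cite{Sut} would suggest. Lemma \ref{lem_dressing}(1)--(3) adapts the standard calculus of dressed energies and dressed charges \cite{KBI}. No Bethe ansatz hypothesis is used in the proofs.

\subsection{Future directions}

When $q=t$ and $\mu=\emptyset$, the variational problem for standard tableaux is solved by the hook integral. We do not know whether its value has an equally simple expression for other parameters. It would also be interesting to find the large deviations of the whole growth diagram of $\qrst$. The interior of the diagram depends on the local probabilities of \cite{AF}, and not only on the weights $\psi_T$.

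\subsection{Outline of paper}

In \S\ref{sec_prelim}, we collect facts about Macdonald polynomials and translate tableaux into height functions. In \S\ref{sec_entropy}, we study $\sigma$ and state the main theorems. The up operator is estimated in \S\ref{sec_up}, and the main theorems are proved in \S\ref{sec_proofs}. In \S\ref{sec_specs}, we treat standard tableaux, $\qrst$, and special values of the parameters.

\section{Preliminaries on Macdonald polynomials}\label{sec_prelim}

Throughout, $q,t\in[0,1)$ are fixed, $0^0=1$, and $y_+=\max(y,0)$. The letter $C$ denotes a positive constant which depends only on $q,t$ and may change from line to line.

\subsection{The monomial expansion and two inner products}

Our reference is \cite[Ch.~VI]{Mac}. Diagrams are drawn in the French convention, and $(i,j)$ is the cell in column $i$ and row $j$. Set
\[
\vt_r=\frac{1-q^r}{1-t^r},\qquad b(a,\ell)=\frac{1-q^at^{\ell+1}}{1-q^{a+1}t^{\ell}},\qquad b_\la=\prod_{c\in\la}b(a_\la(c),\ell_\la(c)),
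\]
where $a_\la$ and $\ell_\la$ are the arm- and leg-lengths. With $\beta=\max(q,t,1/2)$, we have
\begin{equation}\label{eq_decay}
|\log b(a,\ell)|\le C\beta^{a+\ell}.
\end{equation}
In particular, each row of $\la$ contributes a factor between $1/C$ and $C$ to $b_\la$.

A semistandard tableau $T$ of shape $\la/\mu$ with entries at most $N$ is a chain $\mu=T^{(0)}\subseteq\cdots\subseteq T^{(N)}=\la$ whose steps are horizontal strips. By \cite[VI~($7.13'$)]{Mac},
\[
P_{\la/\mu}(x_1,\ldots,x_N)=\sum_T\psi_T\,\x^T,\qquad \psi_T=\prod_k\psi_{T^{(k)}/T^{(k-1)}},
\]
where
\begin{equation}\label{eq_psi}
\psi_{\nu/\la}=\prod_{\substack{i<j\\ \nu'_i=\la'_i,\ \nu'_j>\la'_j}}\frac{b(j-i-1,\nu'_i-\nu'_j)}{b(j-i,\nu'_i-\nu'_j)}.
\end{equation}
Macdonald's product over cells is recovered by telescoping over the $j$ with a given value of $\nu'_j$. The functions $Q_\la=b_\la P_\la$ satisfy the Pieri rule and the Cauchy identity \cite[VI~(6.24), (4.13)]{Mac}:
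\begin{gather}
Q_{(r)}Q_\la=\sum_{|\nu/\la|=r}\psi_{\nu/\la}Q_\nu,\qquad \sum_{r\ge0}Q_{(r)}x^r=\exp\Big(\sum_{r\ge1}\frac{x^rp_r}{r\vt_r}\Big),\label{eq_pieri}\\
\sum_\la P_\la(\x)Q_\la(\mathbf y)=\exp\Big(\sum_{r\ge1}\frac{p_r(\x)p_r(\mathbf y)}{r\vt_r}\Big).\label{eq_cauchy}
\end{gather}
The first sum is over horizontal strips, and the $p_r$ are the power sums.

The $Q_\la$ are orthogonal for Macdonald's inner product, with $\|Q_\la\|^2=b_\la$. The algebra automorphism
\begin{equation}\label{eq_omega}
\omega_{q,t}:p_r\mapsto(-1)^{r-1}\vt_rp_r\qquad\text{sends}\qquad Q_\la(q,t)\mapsto P_{\la'}(t,q),
\end{equation}
and is an isometry from the $(q,t)$- to the $(t,q)$-inner product \cite[VI.5]{Mac}.

The second inner product is that of $L^2$ on the torus $|z_1|=\cdots=|z_N|=1$, for the probability measure with density proportional to $\prod_{i\ne j}(z_i/z_j;q)_\infty/(tz_i/z_j;q)_\infty$. We write $\|\cdot\|_N$ for its norm. The polynomials $Q_\la(z_1,\ldots,z_N)$ vanish if $\la$ has more than $N$ rows. The others are orthogonal, and $\|Q_\la\|_N^2=b_\la\prod_{(i,j)\in\la}b(i-1,N-j)$ \cite[VI~(9.5) and VI.9, Ex.~1(d)]{Mac}. By \eqref{eq_decay},
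\begin{equation}\label{eq_norms}
C^{-1}\|Q_\la\|\le\|Q_\la\|_N\le C\|Q_\la\|\qquad\text{whenever }\la'_1\le N.
\end{equation}
It is essential that $C$ depends on neither $\la$ nor $N$.

\begin{lem}\label{lem_row}
Let $r=\la_1$ and $\bar\la=(\la_2,\la_3,\ldots)$. Then $Q_{(r)}Q_{\bar\la}-Q_\la$ has nonnegative monomial coefficients, and $b_\la\ge b_{\bar\la}/C$.
\end{lem}

\begin{proof}
The horizontal strip $\la/\bar\la$ meets the columns $1,\ldots,r$, so $\psi_{\la/\bar\la}=1$. Now use \eqref{eq_pieri}. The ratio $b_\la/b_{\bar\la}$ is the contribution of the first row.
\end{proof}

\subsection{Tableaux, particles, and height functions}

Extend the border of $\la$ along both axes. For $y\in\R$, let $H_\la(y)$ be the first coordinate of the point $(i,j)$ on the border with $i-j=y$. Thus $H_\emptyset(y)=y_+$ and $\int(H_\la-y_+)\,dy=|\la|$.

For $y\in\Z$, we say that the site $[y,y+1]$ holds a \emph{particle} if $H_\la$ has slope $1$ there, and a \emph{hole} if it has slope $0$. Particles correspond to columns and holes to rows. A cell corresponds to a particle together with a hole to its right, and its arm- and leg-lengths are the numbers of particles and holes between the two. In this way, words with $M$ particles and $N$ holes encode the partitions inside the rectangle $(M^N)$.

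A \emph{height function} on a lattice rectangle $R$ is an integer-valued function on $R\cap\Z^2$ such that
\[
H(y,k)\le H(y,k+1)\le H(y+1,k)\le H(y,k)+1,
\]
each inequality being imposed when both of its points lie in $R$. The rows of $H$ are configurations of particles, and from time $k$ to time $k+1$ each particle either \emph{jumps} one site to the left or \emph{stays}. The three successive differences in the display indicate that the site $[y,y+1]$ holds a jump, a stay, or a hole. If $\la\subseteq(a^a)$, then $H(y,k)=H_{T^{(k)}}(y)$ identifies the tableaux of shape $\la/\mu$ with the height functions on $[-a,a]\times[0,N]$ whose bottom and top rows are $H_\mu$ and $H_\la$.

Call a Lipschitz function on a rectangle or strip \emph{admissible} if its gradient lies almost everywhere in the triangle
\[
\triangle=\{(u,v):0\le v\le u\le1\}.
\]
The integer part of an admissible function is a height function. Conversely, a height function becomes admissible when we interpolate it linearly, cutting each unit square along the diagonal from $(y,k+1)$ to $(y+1,k)$. Both classes are closed under maxima and minima. If $H$ is within $\eps m$ of an affine function of slope $(u,v)$ on an $m\times m$ square, then telescoping gives
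\begin{equation}\label{eq_counts}
(\#\text{jumps},\ \#\text{stays},\ \#\text{holes})=m^2\,(v,\ u-v,\ 1-u)+O(\eps m^2+m).
\end{equation}

An \emph{interacting pair} consists of a stay and a simultaneous jump to its right, both of which begin and end in $R$. Its weight is $b(a,\ell)/b(a+1,\ell)$, where $a$ and $\ell$ count the particles and holes between the two final positions. Let $\wt_R(H)$ be the product of these weights. By \eqref{eq_psi}, the height function of a tableau $T$ has weight $\psi_T$.

\begin{lem}\label{lem_local} Let $H$ be a height function on $R$.
\begin{enumerate}
\item If $H'$ differs from $H$ at $m$ points, then $|\log\wt_R(H)-\log\wt_R(H')|\le Cm$.
\item If $R_1,R_2,\ldots\subseteq R$ are lattice rectangles with disjoint interiors, then
\[
\Big|\log\wt_R(H)-\sum_i\log\wt_{R_i}(H)\Big|\le C\,\mathrm{area}\Big(R\setminus\bigcup_iR_i\Big)+C\sum_i\mathrm{perimeter}(R_i).
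\]
\item $|\log\wt_R(H)|\le C\min(\#\mathrm{jumps},\#\mathrm{stays},\#\mathrm{holes})$.
\end{enumerate}
\end{lem}

\begin{proof}
The weight of a pair depends only on the values of $H$ along the segment that it spans, in two consecutive rows. By \eqref{eq_decay}, the absolute logarithms of the weights of all pairs spanning a given point sum to at most $C\sum_dd\beta^d$. This gives (1) and (2). For (3), note that each pair contains a jump and a stay, and that there is a hole between their initial positions.
\end{proof}

Given functions $H_-\le H_+$, to \emph{clamp} $H$ is to replace it by $\max(H_-,\min(H,H_+))$.

\begin{lem}\label{lem_clamp}
Let $H_-\le H_+$ be height functions. Consider a family of height functions which lie between them outside a fixed set of $m$ points, and which take at most $a$ values at a fixed corner of $R$. The set of clamped functions has total weight at least $a^{-1}e^{-Cm}$ times that of the family.
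\end{lem}

\begin{proof}
A value of $H$ has two possibilities once a neighboring value is known, so clamping is at most $a2^m$-to-one. Now apply Lemma \ref{lem_local}(1).
\end{proof}

\section{The $(q,t)$-entropy}\label{sec_entropy}

\subsection{A Markov chain on the circle}

Write $\langle\chi\rangle$ for the mean of a function on $\R/2\pi\Z$. For $0\le a<1$, let $\Poi_a$ be convolution with the Poisson kernel of radius $a$; it multiplies $e^{ir\theta}$ by $a^{|r|}$. Let $\Theta$ be the operator which fixes constants and multiplies $e^{ir\theta}$ by $\vt_{|r|}$ for $r\ne0$. Then
\[
(1-\Poi_t)\Theta=1-\Poi_q.
\]
Moreover, $\Theta\ge1/C$ on $L^2$, and $\Theta=1+K$, where $(K\chi)(\theta)=\langle K(\theta-\cdot)\chi\rangle$ for a smooth even function $K$ of mean zero.

Fix $\phi\in[0,\pi]$ and let $I=[-\phi,\phi]$. The compression of $\Theta$ to $L^2(I)$ is invertible, so for $\chi\in L^2(I)$ the equation
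\begin{equation}\label{eq_dress}
\chi^\sharp+K(\one_I\chi^\sharp)=\chi
\end{equation}
has a unique solution on $I$. The same equation then defines $\chi^\sharp$ wherever $\chi$ is defined. The function $\chi^\sharp-\chi$ is smooth and bounded by $C\|\chi\|_{L^2(I)}$. If $\chi$ is smooth near $I$, then rescaling $I$ to a fixed interval shows that $\chi^\sharp$ depends smoothly on $\phi$. If $\chi$ is defined on the whole circle, then applying $1-\Poi_t$ to \eqref{eq_dress} gives
\begin{equation}\label{eq_markov}
\chi^\sharp=\Mar\chi^\sharp+(1-\Poi_t)\chi,\qquad\text{where}\quad\Mar\chi=\Poi_q(\one_I\chi)+\Poi_t(\one_{I^c}\chi).
\end{equation}

Put $\rho=\rho_\phi=1^\sharp$. Then $\Mar\rho=\rho$ and $\langle\rho\rangle=1$. Since $\Mar$ is a Markov operator with a strictly positive kernel, $\rho$ is its unique stationary density, and $\rho>0$. Set
\[
u=\langle\one_I\rho\rangle,\qquad\xi=\rho(\phi).
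\]
The form $B(\chi_1,\chi_2)=\langle\one_I\chi_1\chi_2^\sharp\rangle$ is symmetric. For even $\chi$, differentiating \eqref{eq_dress} gives
$\partial_\phi\chi^\sharp=-\frac{1}{2\pi}\chi^\sharp(\phi)\big(K(\cdot-\phi)+K(\cdot+\phi)\big)^\sharp$.
Hence, for even functions which are smooth near $I$,
\begin{equation}\label{eq_krein}
\frac{d}{d\phi}B(\chi_1,\chi_2)=\frac{\chi_2^\sharp(\phi)}{\pi}\Big(\chi_1(\phi)-K(\one_I\chi_1^\sharp)(\phi)\Big)=\frac{\chi_1^\sharp(\phi)\chi_2^\sharp(\phi)}{\pi}.
\end{equation}
In particular $du/d\phi=\xi^2/\pi>0$, so $\phi\mapsto u$ is a diffeomorphism from $[0,\pi]$ to $[0,1]$. We use $u$ as the coordinate, and define
\[
E_\chi(u)=\langle\one_I\chi\rho\rangle=B(\chi,1).
\]

\begin{lem}\label{lem_dressing}
Let $0<u<1$, let $\chi$ be even and smooth near $I$, and put $w=\chi^\sharp-E_\chi'(u)\rho$.
\begin{enumerate}
\item $E'_\chi=\chi^\sharp(\phi)/\xi$. Consequently $w(\pm\phi)=0$.
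\item $E''_\chi=\pi\xi^{-3}w'(\phi)=\pi^2\xi^{-4}E_{\chi''}$.
\end{enumerate}
If $\chi$ is smooth on the whole circle, then in addition:
\begin{enumerate}
\setcounter{enumi}{2}
\item $\int_0^1(E'_\chi)^2\,du=\langle\chi\,\Theta^{-1}\chi\rangle$.
\item If $(1-\Poi_t)\chi'\le0$ on $(0,\pi)$, then $w'\le(1-\Poi_t)\chi'$ on $(0,\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq_krein}. So does (3), because $(E'_\chi)^2\,du=dB(\chi,\chi)$.

For (2), we start from
\begin{equation}\label{eq_w}
w+K(\one_Iw)=\chi-E'_\chi(u).
\end{equation}
Since $w(\pm\phi)=0$, differentiating in $\phi$ or in $\theta$ produces no boundary terms. Thus $\partial_\phi w=-\pi^{-1}\xi^2E''_\chi\,\rho$ and $w'=(\chi')^\sharp$. The total derivative of the identity $w(\phi)=0$ now gives the first equality. Differentiating \eqref{eq_w} twice in $\theta$, we get
\[
\chi''=w''+K(\one_Iw'')-\frac{w'(\phi)}{2\pi}\big(K(\cdot-\phi)+K(\cdot+\phi)\big).
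\]
Multiply by $\one_I\rho$ and take the mean, using $\rho+K(\one_I\rho)=1$. The result is
\[
E_{\chi''}=\langle\one_Iw''\rangle-\frac{w'(\phi)}{\pi}(1-\xi)=\frac{\xi\,w'(\phi)}{\pi},
\]
which is the second equality.

For (4), identify odd functions with their restrictions to $(0,\pi)$. The Poisson kernel is at least as large at $\theta-\theta'$ as at $\theta+\theta'$ when $\theta,\theta'\in(0,\pi)$, so $\Mar$ preserves positivity on this space. Since $\Poi_a\sin=a\sin$, the norm of $\Mar$ on $L^1((0,\pi),\sin\theta\,d\theta)$ is at most $\max(q,t)<1$. By \eqref{eq_markov}, we have $w'=(\chi')^\sharp=\sum_{k\ge0}\Mar^k(1-\Poi_t)\chi'$, and every term is nonpositive.
\end{proof}

We record one more identity. If $E$ is a concave $C^1$ function on $[0,1]$ vanishing at both ends, put $E^*(c)=\max_u\big(E(u)+c(u-\one_{c>0})\big)$. This equals $\int_0^1(E'+c)_+\,du$ for $c\le0$, and $\int_0^1(-E'-c)_+\,du$ for $c>0$. Therefore
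\begin{equation}\label{eq_wulff}
E^*\ge0,\qquad\int_\R E^*(c)\,dc=\frac12\int_0^1(E')^2\,du.
\end{equation}

\subsection{Definition and properties of the entropy}

\begin{defn}
Let $\chi_g(\theta)=\log|1+e^{g+i\theta}|$ and $F(g,u)=E_{\chi_g}(u)$. The \emph{$(q,t)$-entropy} is
\[
\sigma(u,v)=\inf_{g\in\R}\big(F(g,u)-gv\big),\qquad(u,v)\in\triangle.
\]
\end{defn}

The function $F$ is continuous on $\R\times[0,1]$ and smooth for $u<1$. It satisfies
\begin{equation}\label{eq_F}
F(g,0)=0,\qquad F(g,1)=g_+,\qquad F(g,u)=gu+F(-g,u).
\end{equation}
For $g<0$ and $0<\theta<\pi$, we have
\begin{equation}\label{eq_sign}
(1-\Poi_t)\chi_g'=-\sin\theta\left(\frac{e^g}{|1+e^{g+i\theta}|^2}-\frac{te^g}{|1+te^{g+i\theta}|^2}\right)<0,
\end{equation}
because $x/(1+2x\cos\theta+x^2)$ is strictly increasing on $[0,1]$.

\begin{prop}\label{prop_sigma}\
\begin{enumerate}
\item We have $F_{uu}<0<F_{gg}$ on $\R\times(0,1)$. The map $(g,u)\mapsto(u,F_g)$ is a diffeomorphism from this strip onto the interior of $\triangle$, and $g<0$ corresponds to $v<u/2$.
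\item The function $\sigma$ is continuous and concave, it vanishes on $\partial\triangle$, and $\sigma(u,v)=\sigma(u,u-v)$. In the interior it is strictly concave, has gradient $(F_u,-g)$, and satisfies \eqref{eq_MA}.
\item At a point of $\partial\triangle$ other than a vertex, the derivative of $\sigma$ in the direction of any interior point is $+\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $g<0$, Lemma \ref{lem_dressing}(2),(4) bounds $F_{uu}$ above by $\pi\xi^{-3}$ times the value of \eqref{eq_sign} at $\phi$. This bound stays strictly negative as $g\to0$. By \eqref{eq_F}, $F_{uu}<0$ for all $g$. Since $\chi_g(\theta)$ is harmonic in $(g,\theta)$, Lemma \ref{lem_dressing}(2) gives
\begin{equation}\label{eq_pde}
F_{uu}+\pi^2\xi^{-4}F_{gg}=0.
\end{equation}
Hence $F_{gg}>0$. The values of $F_g$ at $g=-\infty,0,+\infty$ are $0$, $u/2$, $u$.

(2) As an infimum of continuous concave functions, $\sigma$ is concave and upper semicontinuous. The symmetry and the boundary values follow from \eqref{eq_F}, together with $F\ge0$ and $F(-\infty,u)=0$. Thus $\sigma\ge0$, which gives continuity at the boundary. In the interior, the infimum is attained where $F_g=v$. Differentiating, we find $\nabla\sigma=(F_u,-g)$ and $\sigma_{vv}=-1/F_{gg}$, and the Hessian has determinant $-F_{uu}/F_{gg}=\pi^2\xi^{-4}$.

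(3) By \cite[Thm.~23.3]{Roc}, it suffices to show that $\sigma$ has no supporting affine function at such a point. On the sides $v=0$ and $v=u$, this holds because $\sigma_v=-g$ is unbounded. A supporting affine function at $(1,v)$, with $0<v<1$, would have the form $c(1-u)$. We would then have $F(0,u)=\sigma(u,u/2)\le c(1-u)$. This is impossible, because $F_u(0,u)=(\chi_0(\phi)+O(1))/\xi$ tends to $-\infty$ as $u\to1$.
\end{proof}

\subsection{The variational principle}

Let $L$ tend to infinity through any sequence of integers. A \emph{profile} is a Lipschitz function $\Omega$ on $\R$ with $0\le\Omega'\le1$ and $\Omega(y)=y_+$ for large $|y|$. Its \emph{area} is
\begin{equation}\label{eq_area}
\int(\Omega-y_+)\,dy=-\int y\,(\Omega'-\one_{y>0})\,dy.
\end{equation}
For partitions $\la$ depending on $L$, we write $\la\to\Omega$ if $H_\la(Ly)/L\to\Omega(y)$ uniformly, and there is an integer $X$ such that each $\la$ fits in a square of side $XL$.

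Fix a positive integer $\kappa$; the number of variables will be $\kappa L$. (Taking $\kappa=1$ loses no generality, but other values are needed in the proofs.) We make the following assumptions.
\begin{itemize}
\item We have $\mu\to\Omega_0$ and $\la\to\Omega_1$, and for each $L$ there is at least one semistandard tableau of shape $\la/\mu$ with entries at most $\kappa L$.
\item The numbers $x_1,\ldots,x_{\kappa L}$, which may depend on $L$, are positive, and the step functions $\tau\mapsto\log x_{\lceil L\tau\rceil}$ converge in $L^1[0,\kappa]$ to a function $\gamma$.
\end{itemize}
Let $\A$ be the set of admissible functions $h(y,\tau)$ on $\R\times[0,\kappa]$ with $h(\cdot,0)=\Omega_0$ and $h(\cdot,\kappa)=\Omega_1$. Define
\[
\E(h)=\iint\big(\sigma(h_y,h_\tau)+\gamma(\tau)h_\tau\big)\,dy\,d\tau.
\]

\begin{thm}\label{thm_main}
The functional $\E$ has a unique maximizer $h^*$ in $\A$, and
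\[
\lim_{L\to\infty}\frac1{L^2}\log P_{\la/\mu}(x_1,\ldots,x_{\kappa L};q,t)=\E(h^*).
\]
\end{thm}

For a tableau $T$ with height function $H$, write $h^T(y,\tau)=H(Ly,L\tau)/L$.

\begin{thm}\label{thm_ldp}
Choose a tableau $T$ of shape $\la/\mu$ with probability proportional to $\psi_T\,\x^T$. Then $h^T$ satisfies a large deviation principle for the uniform norm, with speed $L^2$. The rate function is $\E(h^*)-\E(h)$ on $\A$, and $+\infty$ elsewhere. In particular, $h^T\to h^*$ in probability.
\end{thm}

Both theorems are proved in \S\ref{sec_proofs}. They require no regularity of $\Omega_0$ and $\Omega_1$.

\begin{rem}
Suppose that $\gamma$ is constant. On an open set where $h^*$ is smooth with gradient in the interior of $\triangle$, the Euler--Lagrange equation is the system $u_\tau=\partial_yF_g$, $g_\tau=\partial_yF_u$. By \eqref{eq_pde}, it is equivalent to a single equation for $z=e^{g+i\phi}$:
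\[
z_\tau=\big(F_{gu}+i\pi\xi^{-2}F_{gg}\big)\,z_y.
\]
For $q=t$ the coefficient is $z/(1+z)$, and this is the complex Burgers equation of \cite{KO}.
\end{rem}

\section{The up operator in a rectangle}\label{sec_up}

By the Pieri rule, the $Q_\la$ with $\la\not\subseteq(M^N)$ span an ideal in the algebra of symmetric functions. Let $V_{M,N}$ be the quotient algebra, with orthonormal basis $Q_\la/\sqrt{b_\la}$, $\la\subseteq(M^N)$. Formal series of symmetric functions act on $V_{M,N}$ by multiplication. The \emph{up operator} $U_x$ is multiplication by $\sum_rQ_{(r)}x^r$. Its matrix entries are
\begin{equation}\label{eq_entries}
x^{|\nu/\la|}\,\psi_{\nu/\la}\sqrt{b_\nu/b_\la}
\end{equation}
when $\nu/\la$ is a horizontal strip, and zero otherwise.

\begin{prop}\label{prop_norm}
For all $g<0$ and all $M,N$ with $M+N>0$, the norm of $U_{e^g}$ on $V_{M,N}$ is at most
\[
C\exp\left((M+N)\,F\Big(g,\frac{M}{M+N}\Big)\right).
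\]
\end{prop}

To a real function $\chi=c_0+\sum_{r\ge1}c_r\cos r\theta$ with $\sum|c_r|<\infty$, we associate the series
\[
\Gamma[\chi]=\exp\Big(\sum_{r\ge1}(-1)^{r-1}\frac{c_r}{\vt_r}\,p_r\Big).
\]
Thus $\Gamma$ turns sums into products, and $\Gamma[\chi_g]=U_{e^g}$ for $g<0$, by \eqref{eq_pieri}.

\begin{lem}\label{lem_two_tori}
As operators on $V_{M,N}$,
\[
\|\Gamma[\Theta\chi]\|\le Ce^{N(\langle\chi\rangle-\min\chi)},\qquad\qquad\|\Gamma[\chi]\|\le Ce^{M(\max\chi-\langle\chi\rangle)}.
\]
\end{lem}

\begin{proof}
Let $G=\exp\sum a_rp_r$ with $a_r$ real and $\sum|a_r|<\infty$, and let $f$ be a combination of the $Q_\la$ with $\la\subseteq(M^N)$. On the $N$-dimensional torus, $Gf$ is the uniformly convergent sum of its homogeneous components. Passing to $V_{M,N}$ discards some terms of its orthogonal expansion in the $Q_\nu$. By \eqref{eq_norms}, the norm of the image is at most $C\|Gf\|_N$, and hence at most $C\sup|G|\cdot\|f\|$. On the torus,
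\[
|G(e^{i\theta_1},\ldots,e^{i\theta_N})|=\prod_{j=1}^N\exp\sum_{r\ge1}a_r\cos r\theta_j.
\]
For $G=\Gamma[\Theta\chi]$, the inner sum is $\langle\chi\rangle-\chi(\theta_j+\pi)$. This proves the first bound.

By \eqref{eq_omega}, $\omega_{q,t}$ is an isometric isomorphism of algebras from $V_{M,N}$ to the algebra $V_{N,M}$ with parameters $(t,q)$. It sends $\Gamma[\chi]$ to $\exp\sum c_rp_r$. The same argument on the $M$-dimensional torus proves the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_norm}]
If $MN=0$, then the norm is $1$ and $F=0$. Otherwise let $u=M/(M+N)$, and let $w$ be the function of Lemma \ref{lem_dressing} for $\chi=\chi_g$. It is even and vanishes at $\phi$, and it decreases on $(0,\pi)$ by \eqref{eq_sign}. Therefore $w_1=\one_Iw$ and $w_2=-\one_{I^c}w$ are nonnegative. They are Lipschitz, so their Fourier series converge absolutely. Equation \eqref{eq_w} reads
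\begin{equation}\label{eq_split}
\chi_g=F_u+\Theta w_1-w_2,
\end{equation}
which gives the factorization
\[
U_{e^g}=\Gamma[\Theta w_1]\,\Gamma[-w_2].
\]
By Lemma \ref{lem_two_tori}, the norm is at most $C\exp(N\langle w_1\rangle+M\langle w_2\rangle)$.

Now $\langle w_1\rangle=B(1,\chi_g-F_u)=F-uF_u$. Taking the mean of \eqref{eq_split}, with $\langle\chi_g\rangle=0$, gives $\langle w_2\rangle=F+(1-u)F_u$. Since $Nu=M(1-u)$, the exponent equals $(M+N)F$.
\end{proof}

\section{Proofs of Theorems \ref{thm_main} and \ref{thm_ldp}}\label{sec_proofs}

In \S\ref{sec_local}, we define an entropy $S$ directly from the weights. In \S\ref{sec_equal}, we show that $S=\sigma$. The theorems are deduced in \S\ref{sec_boundary}.

\subsection{The local entropy}\label{sec_local}

For $s=(u,v)\in\triangle$, put $\ell_s(y,k)=uy+vk$. Let $Z_m(s,\eps)$ be the total weight of the height functions on $[0,m]^2$ with $|H-\ell_s|\le\eps m$, and define
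\[
S(s,\eps)=\limsup_{m\to\infty}\frac{\log Z_m(s,\eps)}{m^2},\qquad S(s)=\inf_{\eps>0}S(s,\eps).
\]
These numbers lie in $[-C,C]$. The function $S$ is upper semicontinuous, because $Z_m(s',\eps)\le Z_m(s,2\eps)$ for $s'$ near $s$.

Let $D=[-X,X]\times[0,\kappa]$. For an admissible function $h$ on $D$, let $W_L(h,\delta)$ be the total weight of the height functions on $LD$ which are within $\delta L$ of $Lh(\cdot/L)$.

\begin{lem}\label{lem_upper}
We have $\displaystyle\inf_{\delta>0}\limsup_{L\to\infty}L^{-2}\log W_L(h,\delta)\le\iint_DS(\nabla h)$.
\end{lem}

\begin{proof}
Divide $D$ into squares of side $1/d$, and take $\delta=d^{-2}$. If $h$ is differentiable at $z$, then on the square containing $z$ it is within $\eps_d(z)/d$ of its tangent plane at $z$, where $\eps_d(z)\to0$ as $d\to\infty$. On each square, let $S_d$ be the infimum of $S(\nabla h(z),\eps_d(z)+2/d)$ over the points of differentiability in that square.

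After dilation by $L$, each square contains a lattice square of side $\lfloor L/d\rfloor-1$, and these cover all but $O(L)$ lattice points. By Lemma \ref{lem_local}(2), $\limsup_LL^{-2}\log W_L(h,\delta)\le\iint_DS_d$. We have $S_d\le C$, and $\limsup_dS_d\le S(\nabla h)$ almost everywhere by Rademacher's theorem. Fatou's lemma completes the proof.
\end{proof}

\begin{lem}\label{lem_tile}
Let $s$ be an interior point of $\triangle$, and let $\eta>0$. There are arbitrarily large $m$ such that, for every $c\in\R$, the height functions on $[0,m]^2$ which equal $\lfloor\ell_s+c\rfloor$ on the boundary have total weight at least $\exp(m^2(S(s)-\eta))$.
\end{lem}

\begin{proof}
We may assume that $0\le c<1$. Let $d(\cdot)$ be the distance to the boundary of the square. Choose $\alpha>0$, depending only on $s$, so that $\ell_s\pm\alpha d$ are admissible. Clamp the functions counted by $Z_m(s,\eps)$ between $\lfloor\ell_s+c\pm\alpha d\rfloor$. This can change them only where $\alpha d<\eps m+1$, that is, at $O((\eps m^2+m)/\alpha)$ points. Apply Lemma \ref{lem_clamp}, first choosing $\eps$ small, and then choosing $m$ along a sequence which realizes $S(s,\eps)$.
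\end{proof}

We will use this lemma as follows. Suppose that a height function is the integer part of an affine function of slope $s$ on the dilate $L\Sigma$ of a polygon $\Sigma$. Pack $L\Sigma$ with $m\times m$ squares, and replace the function inside each square, independently, by any height function with the same boundary values. We call this \emph{refilling} $L\Sigma$. It produces height functions within $2m$ of the original one. The error in Lemma \ref{lem_local}(2) coming from $L\Sigma$ is $O(mL+L^2/m)$, so the region contributes at least $L^2\,\mathrm{area}(\Sigma)(S(s)-2\eta)$ to the logarithm of the total weight, once $m$ and then $L$ are large.

\begin{lem}\label{lem_reflect}
In the interior of $\triangle$, we have $S(u,v)=S(u,u-v)$.
\end{lem}

\begin{proof}
Consider the involution $H\mapsto\widetilde H(y,k)=-H(-y-k,k)$ on height functions on $\Z^2$. It takes slope $(u,v)$ to slope $(u,u-v)$, reverses the order of the sites, and exchanges jumps with stays. It therefore maps interacting pairs to interacting pairs of the same weight. Start from $\lfloor\ell_{(u,v)}\rfloor$, refill the parallelogram corresponding to $[0,L]^2$, and apply the involution. The pairs which do not come from a single small square are estimated as in Lemma \ref{lem_local}(2). We obtain $S(u,u-v)\ge S(u,v)-2\eta$ for every $\eta>0$, and the claim follows by symmetry.
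\end{proof}

Finally, we explain how the variables enter. Under our assumption on $\x$,
\begin{equation}\label{eq_linear}
L^{-2}\log\x^T=\iint_D\gamma(\tau)\,h^T_\tau+o(1),
\end{equation}
uniformly over tableaux whose shapes fit in a square of side $XL$. The functions $h^T$ lie in the compact set of admissible functions on $D$ which equal $y_+$ for $y=\pm X$. On this set, uniform convergence implies weak-$*$ convergence of gradients, so the integral in \eqref{eq_linear} is a continuous functional.

\subsection{Computing the local entropy}\label{sec_equal}

\begin{prop}\label{prop_le}
We have $S\le\sigma$ on $\triangle$.
\end{prop}

\begin{proof}
First let $s\in\partial\triangle$. By \eqref{eq_counts}, one of the three types (jumps, stays, holes) occurs only $O(\eps m^2+m)$ times in each function counted by $Z_m(s,\eps)$. The positions of these occurrences and the boundary values determine $H$. Together with Lemma \ref{lem_local}(3), this gives $S(s)\le0=\sigma(s)$.

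Now let $s=(u,v)$ be an interior point, and fix $g<0$. Among the functions counted by $Z_m(s,\eps)$, fix the values on the left and right sides of the square; there are $e^{O(m)}$ choices. These values determine the number of particles in each row. They also determine whether, between times $k$ and $k+1$, a particle leaves from the first site, and whether one enters at the last site.

Replace a leaving particle in row $k$, and an entering particle in row $k+1$, by a hole. The two words now encode partitions $\la$ and $\nu$ in the same rectangle $(M^N)$, where $M+N=m$ and $M=um+O(\eps m+1)$. The diagram $\nu/\la$ is a horizontal strip, and the interacting pairs at time $k$ have total weight $\psi_{\nu/\la}$.

For a word $\mathsf w$, write $b_{\mathsf w}$ for the number $b_\la$ of the partition that it encodes. Let $A_k$ be the matrix whose entry for a possible pair of rows $\mathsf w,\mathsf w'$ at times $k,k+1$ is
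\[
e^{g|\nu/\la|}\,\psi_{\nu/\la}\sqrt{b_{\mathsf w'}/b_{\mathsf w}}.
\]
By \eqref{eq_decay}, changing the first or last letter of a word changes $b_{\mathsf w}$ by a bounded factor. Hence $A_k$ is entrywise at most $C$ times a submatrix of \eqref{eq_entries}. All entries are nonnegative, so Proposition \ref{prop_norm} gives $\|A_k\|\le Ce^{mF(g,M/m)}$.

In the product $A_{m-1}\cdots A_0$, the square roots telescope to a factor $e^{O(m)}$. The matrices have size at most $2^m$, and $\sum_k|\nu/\la|=vm^2+O(\eps m^2+m)$. Letting $m\to\infty$ and then $\eps\to0$, we obtain
\[
S(u,v)\le F(g,u)-gv\qquad\text{for all }g<0.
\]
By Proposition \ref{prop_sigma}(1), this proves $S\le\sigma$ for $v\le u/2$. Lemma \ref{lem_reflect} gives the other half of the triangle.
\end{proof}

\begin{prop}\label{prop_eq}
We have $S=\sigma$ on $\triangle$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_reflect} and upper semicontinuity, it suffices to treat the points $s_1=(u_1,F_g(g_1,u_1))$ with $g_1<0$ and $0<u_1<1$. Suppose that $S(s_1)<\sigma(s_1)$. For $g<0$ and $c\in\R$, put
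\begin{align*}
F^*(g,c)&=\max_{0\le u\le1}\big(F(g,u)+c(u-\one_{c>0})\big),\\
S^*(g,c)&=\max_{(u,v)\in\triangle}\big(S(u,v)+gv+c(u-\one_{c>0})\big).
\end{align*}
Both functions are continuous, and $S^*\le F^*$ by Proposition \ref{prop_le}. Let $c_1=-F_u(g_1,u_1)$. With $\sigma$ in place of $S$, the second maximum at $(g_1,c_1)$ would equal $F^*(g_1,c_1)$, and it would be attained only at $s_1$. Hence $S^*<F^*$ in a neighborhood of $(g_1,c_1)$.

Put $g_0=g_1/2$. By \eqref{eq_wulff} and Lemma \ref{lem_dressing}(3),
\begin{equation}\label{eq_volume}
4\int_{-\infty}^{g_0}\int_\R F^*\,dc\,dg=2\int_{-\infty}^{g_0}\sum_{r\ge1}\frac{e^{2rg}}{2r^2\vt_r}\,dg=\frac12\sum_{r\ge1}\frac{e^{2rg_0}}{r^3\vt_r}.
\end{equation}

We compare this with the Cauchy identity. Fix $\kappa$, and take $x_k=\exp(g_0-\kappa+k/L)$ for $1\le k\le\kappa L$, so that $\gamma(\tau)=g_0-\kappa+\tau$. By \eqref{eq_cauchy}, the sum $\Pi=\sum_\la P_\la(\x)Q_\la(\x)$ satisfies
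\[
\lim_{L\to\infty}\frac{\log\Pi}{L^2}=\sum_{r\ge1}\frac{e^{2rg_0}(1-e^{-r\kappa})^2}{r^3\vt_r}.
\]
By Lemma \ref{lem_row}, the terms with $\la_1=r$ contribute at most $CQ_{(r)}(\x)^2\,\Pi$. Evaluating the series in \eqref{eq_pieri} at $x=e^{-g_0/2}$ shows that $Q_{(r)}(\x)\le e^{rg_0/2+O(L)}$. So for every sufficiently large $X\ge\kappa$, at least half of $\Pi$ comes from the partitions inside a square of side $XL$. These have $b_\la=e^{O(L)}$, so the sum of $P_\la(\x)$ over them is at least $\Pi^{1/2}e^{-O(L)}$. Lemma \ref{lem_upper}, equation \eqref{eq_linear}, and compactness now give
\begin{equation}\label{eq_cauchy_bound}
\frac12\sum_{r\ge1}\frac{e^{2rg_0}(1-e^{-r\kappa})^2}{r^3\vt_r}\le\sup_h\iint_D\big(S(\nabla h)+\gamma h_\tau\big),
\end{equation}
where $h$ ranges over the admissible functions equal to $y_+$ on the bottom and the two sides of $D$.

Write $\gamma(\tau)=g(\tau)-\frac12(\kappa-\tau)$, where $g(\tau)=g_0-\frac12(\kappa-\tau)$. Integrating by parts and using \eqref{eq_area}, we find
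\[
-\frac12\iint_D(\kappa-\tau)h_\tau=-\frac12\iint_D(h-y_+)=\iint_D\frac y2\,(h_y-\one_{y>0}).
\]
Thus the right-hand side of \eqref{eq_cauchy_bound} is at most
\[
\iint_DS^*\Big(g(\tau),\frac y2\Big)\,dy\,d\tau=4\int_{g_0-\kappa/2}^{g_0}\int_{-X/2}^{X/2}S^*\,dc\,dg.
\]
For large $\kappa$, the domain of integration contains a fixed neighborhood of $(g_1,c_1)$. Since $F^*\ge0$, the last integral is smaller than \eqref{eq_volume} by at least a positive constant independent of $\kappa$. But the left-hand side of \eqref{eq_cauchy_bound} tends to \eqref{eq_volume} as $\kappa\to\infty$. This is a contradiction.
\end{proof}

\subsection{Boundary conditions and uniqueness}\label{sec_boundary}

The smallest and largest height functions of tableaux of shape $\la/\mu$ are
\[
H_-(y,k)=\max\big(H_\mu(y),H_\la(y+k-\kappa L)\big),\qquad H_+(y,k)=\min\big(H_\la(y),H_\mu(y+k)\big).
\]
Indeed, these are height functions, every tableau lies between them, and they have the correct boundary values because some tableau exists. Their rescaled limits $h_\pm$ are given by the same formulas, and they are the extreme elements of $\A$. Almost everywhere, $\nabla h_\pm$ satisfies $v=0$ or $v=u$.

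\begin{lem}\label{lem_lower}
For $h\in\A$ and $\delta>0$,
\[
\liminf_{L\to\infty}\frac1{L^2}\log\sum_{T:\,\|h^T-h\|_\infty\le\delta}\psi_T\ \ge\ \iint_D\sigma(\nabla h),
\]
where $T$ ranges over the tableaux of shape $\la/\mu$ with entries at most $\kappa L$.
\end{lem}

\begin{proof}
Let $G$ be the open set where $h_-<h<h_+$. Almost everywhere outside $G$, the gradient of $h$ agrees with that of $h_-$ or $h_+$, so it lies in $\partial\triangle$ and $\sigma(\nabla h)=0$.

Fix $\eta>0$, and divide $D$ into closed squares of side $1/d$. Call a square \emph{free} if it is contained in $G$. Call any other square \emph{rigid} if $h$ is within $\eta/d$ on it of an affine function with slope in $\partial\triangle$. For large $d$, the free squares cover $G$ up to area $\eta$, and the free and rigid squares together cover $D$ up to area $\eta$.

We can approximate $h$, uniformly and with gradients converging in $L^1$, by piecewise affine functions with slopes in the interior of $\triangle$. To do so, mix $h$ with an affine function of interior slope, dilate slightly about the center of $D$, mollify, and interpolate on a fine triangulation. Choose such an approximation $\hat h$ which is within $\min(\delta/2,\eta/d)$ of $h$, lies strictly between $h_-$ and $h_+$ on the free squares, and satisfies $\iint|\sigma(\nabla\hat h)-\sigma(\nabla h)|\le\eta$.

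Clamp $\lfloor L\hat h(\cdot/L)\rfloor$ between $H_-$ and $H_+$. The result is the height function of a tableau. Its rescaled distance from $h$ is at most $\|\hat h-h\|_\infty+o(1)$, and for large $L$ the clamping has no effect on the free squares. Now refill each affine piece of $\hat h$ inside each free square. This gives a family of tableaux with $\|h^T-h\|_\infty\le\delta$.

We estimate the logarithm of its total weight by Lemma \ref{lem_local}(2). By Proposition \ref{prop_eq}, the free squares contribute at least $L^2(\iint\sigma(\nabla h)-O(\eta))$. The rigid squares contribute $O(\eta L^2)$, by \eqref{eq_counts} and Lemma \ref{lem_local}(3), and so does the remaining area. The implied constants do not depend on $\eta$, so the lemma follows.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm_main} and \ref{thm_ldp}]
Let $h\in\A$. By Lemmas \ref{lem_upper} and \ref{lem_lower}, Proposition \ref{prop_eq}, and \eqref{eq_linear}, the upper and lower limits as $L\to\infty$ of
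\[
\frac1{L^2}\log\sum_{T:\,\|h^T-h\|_\infty\le\delta}\psi_T\,\x^T
\]
both tend to $\E(h)$ as $\delta\to0$. If $h\notin\A$, the sum is empty for small $\delta$ and large $L$. These local estimates show that $\E$ is upper semicontinuous, so it attains its maximum on $\A$. All the $h^T$ lie in one compact set, so a finite covering gives the limit in Theorem \ref{thm_main} and the large deviation principle (see \cite[Thm.~4.1.11]{DZ}).

It remains to prove uniqueness. Suppose that $h_0\ne h_1$ are maximizers, and let $h$ be their average. By concavity, $h$ is a maximizer, and for almost every point $\sigma$ is affine on the segment from $\nabla h_0$ to $\nabla h_1$. The set $\Sigma=\{\nabla h_0\ne\nabla h_1\}$ has positive measure. By Proposition \ref{prop_sigma}(2), almost everywhere on $\Sigma$ this segment lies in a side of $\triangle$, so $\nabla h$ is a boundary point other than a vertex.

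Since $h_0=h_1$ wherever $h_-=h_+$, the set $\Sigma$ has a density point $z$ with $h_-(z)<h_+(z)$. Take an affine function of interior slope whose value at $z$ is strictly between these numbers, and clamp it between $h_-$ and $h_+$. This gives $\hat h\in\A$ with interior slope near $z$. As $\eps$ decreases to $0$, the quotients
\[
\eps^{-1}\Big(\sigma\big((1-\eps)\nabla h+\eps\nabla\hat h\big)-\sigma(\nabla h)\Big)
\]
increase, and they are bounded below. By Proposition \ref{prop_sigma}(3), they tend to $+\infty$ on a set of positive measure. Hence $\E((1-\eps)h+\eps\hat h)>\E(h)$ for small $\eps$, a contradiction.
\end{proof}

\section{Specializations}\label{sec_specs}

\subsection{Standard tableaux: an asymptotic hook-length formula}

Let $f_{\la/\mu}(q,t)$ be the sum of $\psi_T$ over the standard tableaux of shape $\la/\mu$. Put $J=E_{\cos}$. This function vanishes at $0$ and $1$, and it is strictly concave by Lemma \ref{lem_dressing}(2),(4). For $0\le u\le1$ and $v\ge0$, define
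\[
\sigma_\infty(u,v)=\inf_{g\in\R}\big(e^gJ(u)-gv\big)=v\log\frac{eJ(u)}{v}.
\]
This concave function is $0$ for $v=0$, and $-\infty$ for $J(u)=0<v$. Let $\A_\infty$ be the set of continuous functions $h\in W^{1,1}_{\rm loc}(\R\times[0,1])$ with $0\le h_y\le1$, $h_\tau\ge0$, $h(\cdot,0)=\Omega_0$, and $h(\cdot,1)=\Omega_1$.

\begin{thm}\label{thm_standard}
Suppose that $\mu\subseteq\la$, $\mu\to\Omega_0$, and $\la\to\Omega_1$, and write $n=|\la/\mu|$. Then
\[
\lim_{L\to\infty}\frac1{L^2}\log\left(\frac{L^n}{n!}\,f_{\la/\mu}(q,t)\right)=\max_{h\in\A_\infty}\iint h_\tau\log\frac{eJ(h_y)}{h_\tau}\,dy\,d\tau.
\]
\end{thm}

We denote the limit by $Y(\Omega_0,\Omega_1)$. The proof begins with a weighted version of the classical comparison between the volume of an order polytope and its number of lattice points.

\begin{lem}\label{lem_compare}
Let $P_{\la/\mu}[\kappa]$ be the value of $P_{\la/\mu}$ at $\kappa L$ variables equal to $1/\kappa$. Then
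\[
\lim_{\kappa\to\infty}\limsup_{L\to\infty}\frac1{L^2}\left|\log\Big(\frac{L^n}{n!}f_{\la/\mu}(q,t)\Big)-\log P_{\la/\mu}[\kappa]\right|=0.
\]
\end{lem}

\begin{proof}
A \emph{real tableau} $U$ is a filling of $\la/\mu$ by distinct positive reals, increasing along rows and columns. Let $\psi_U$ be the weight of the standard tableau with the same relative order. The integral of $\psi_U$ over the real tableaux with entries at most $aL$ is $V(a)=(aL)^nf_{\la/\mu}(q,t)/n!$.

For either kind of tableau, \eqref{eq_psi} has one factor for each cell $c\in\la/\mu$ and each column to its left. Give the entry $0$ to the cells of $\mu$, and $\infty$ to the cells outside $\la$. Move up the chosen column, starting in the row of $c$, to the first cell $c'$ whose entry is at least that of $c$. The factor is $1$ if the two entries are equal, and otherwise it depends only on $c'-c$. Its logarithm is $O(\beta^{|c-c'|})$, where $|c-c'|$ is the lattice distance. If this factor differs for two tableaux, then the lower of their two cells $c'$ compares differently with $c$ in the two tableaux. Therefore $|\log\psi_T|\le Cn$, and
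\begin{equation}\label{eq_order}
|\log\psi_T-\log\psi_U|\le C\sum\beta^{|c-c'|},
\end{equation}
where the sum is over the pairs of cells whose entries compare differently in $T$ and $U$.

Fix $\eta>0$, and choose $d$ so that the pairs with $|c-c'|>d$ contribute at most $\eta L^2$ to the sum. Call a tableau \emph{bad} if it has more than $\eta L^2$ pairs of distinct cells at distance at most $d$ whose entries differ by at most $d+1$. Consider either the semistandard tableaux with entries at most $\kappa L$, under counting measure, or the real tableaux with entries at most $(\kappa-X)L$, under Lebesgue measure. We claim that for large $\kappa$, bad tableaux carry at most half of the total weight.

In this paragraph, constants may depend on $X,d,\eta$, but not on $\kappa$. A bad tableau has $m=\lceil\eta'L^2\rceil$ disjoint pairs of the above kind, for some constant $\eta'>0$. There are $e^{O(L^2)}$ ways to choose these pairs. Set aside one cell of each; its entry is confined to a set of measure at most $2d+3$. If $k$ cells remain in a row, their entries range over a set of measure at most $((\kappa+X)L)^k/k!\le(\kappa+X)^ke^L$. So the bad tableaux have measure at most $e^{O(L^2)}(\kappa+X)^{n-m}$. On the other hand, assigning consecutive intervals of entries to the antidiagonals shows that all tableaux together have measure at least $\lfloor(\kappa-X)/2X\rfloor^n$. Since all weights are $e^{O(L^2)}$, the bad tableaux carry a fraction at most $e^{O(L^2)}\kappa^{-m}$ of the weight when $\kappa\ge5X$. This proves the claim.

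To a semistandard tableau $T$, associate the unit cube of fillings $U$ with $\lceil U(i,j)\rceil=T(i,j)+i$. These cubes are disjoint, and up to a null set they consist of real tableaux with entries at most $(\kappa+X)L$. Conversely, to a real tableau $U$ with entries at most $(\kappa-X)L$, associate the semistandard tableau $T(i,j)=\lceil U(i,j)\rceil+j$. This map has fibers of volume at most $1$.

In both constructions, two cells can compare differently only if their original entries differ by at most $|c-c'|+1$. Thus \eqref{eq_order} is at most $C\eta L^2$ unless the original tableau is bad. We conclude that
\[
\tfrac12e^{-C\eta L^2}\,V(\kappa-X)\le\kappa^nP_{\la/\mu}[\kappa]\le2e^{C\eta L^2}\,V(\kappa+X).
\]
Since $V(a)=a^nV(1)$ and $n\le X^2L^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_standard}]
Let $\kappa\ge X$. Apply Theorem \ref{thm_main} and rescale time to $[0,1]$. We find that $L^{-2}\log P_{\la/\mu}[\kappa]$ converges to the maximum $Y_\kappa$ of $\iint\sigma_\kappa(\nabla h)$ over the $h\in\A_\infty$ with $h_\tau\le\kappa h_y$, where
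\[
\sigma_\kappa(u,v)=\kappa\,\sigma(u,v/\kappa)-v\log\kappa=\inf_g\big(\kappa F(g-\log\kappa,u)-gv\big).
\]
By Lemma \ref{lem_compare}, the limit $Y$ in the theorem exists, is finite, and equals $\lim_\kappa Y_\kappa$. It exists along every sequence of shapes with the given limits. A diagonal argument therefore shows that $Y$ is continuous in $(\Omega_0,\Omega_1)$ for fixed $X$. To identify $Y$, we use
\begin{equation}\label{eq_F_limit}
\kappa F(g-\log\kappa,u)=e^gJ(u)+O(1/\kappa),
\end{equation}
which holds uniformly in $u$ and for bounded $g$.

\medskip\noindent\textbf{Upper bound.} Let $h^\kappa$ attain $Y_\kappa$, and let $D=[-X,X]\times[0,1]$. For $a\ge1$, put $\sigma^{(a)}(u,v)=\min_{|g|\le a}(e^gJ(u)-gv)$. By \eqref{eq_F_limit},
\[
\liminf_{\kappa\to\infty}\iint_D\sigma^{(a)}(\nabla h^\kappa)\ge Y.
\]
Since $\sigma^{(a)}\le1-a(v-e^a)_+$, we get $\limsup_\kappa\iint_D(h^\kappa_\tau-e^a)_+\le(2X-Y)/a$. So the functions $h^\kappa_\tau$ are uniformly integrable. As the $h^\kappa$ are also Lipschitz in $y$, a subsequence converges uniformly, and weakly in $W^{1,1}(D)$, to some $h\in\A_\infty$. The function $\sigma^{(a)}$ is concave and Lipschitz, so its integral is weakly upper semicontinuous, and $\iint_D\sigma^{(a)}(\nabla h)\ge Y$. Letting $a\to\infty$, monotone convergence gives $\iint\sigma_\infty(\nabla h)\ge Y$.

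\medskip\noindent\textbf{Lower bound.} Let $h\in\A_\infty$. First suppose that $h_\tau$ is bounded, and that $h_y$ stays away from $0$ and $1$ where $h_\tau>0$. Then $h$ competes for $Y_\kappa$ when $\kappa$ is large. By \eqref{eq_F_limit} and convexity in $g$, we have $\sigma_\kappa\to\sigma_\infty$ pointwise for $0<u<1$. By concavity, the $\sigma_\kappa$ are uniformly bounded below on compact rectangles in this range, and they vanish for $v=0$. Fatou's lemma gives $Y\ge\iint\sigma_\infty(\nabla h)$.

For general $h$ with finite integral, extend $h$ to be constant in $\tau$ outside $[0,1]$, and convolve with an even mollifier of radius $\delta$. Rescale the time interval $[-\delta,1+\delta]$ to $[0,1]$. Finally, take the convex combination, with weight $\delta$, with the constant-in-time profile which has slope $1/2$ on $[-X-2,X+2]$ and equals $y_+$ elsewhere. The new function is of the kind just treated. By concavity, its integral is at least $\iint\sigma_\infty(\nabla h)-O(\delta)$, and its boundary profiles tend to $\Omega_0$ and $\Omega_1$ as $\delta\to0$. The continuity of $Y$ gives $Y\ge\iint\sigma_\infty(\nabla h)$.
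\end{proof}

\subsection{The hook integral for $\qrst$}

By \cite[\S4.6]{AF}, $\qrst$ sends a uniformly random permutation to a given pair $(T_1,T_2)$ of standard tableaux of shape $\la$ with probability $\vt_1^nb_\la\psi_{T_1}\psi_{T_2}/n!$. Summing over the pairs gives \eqref{eq_plancherel}. For a profile $\Omega$ of area $1$, define
\[
\mathcal I(\Omega)=1-\log\vt_1-2Y(y_+,\Omega).
\]

\begin{cor}\label{cor_qrst}
Let $L=\lfloor\sqrt n\rfloor$, and let $\la$ be partitions of $n$ with $\la\to\Omega$. Then
\[
\mathbb M_n(\la)=\exp\big(-n\,\mathcal I(\Omega)+o(n)\big).
\]
The functional $\mathcal I$ is nonnegative, and its only zero is
$\Omega^*(y)=\max_{0\le u\le1}\big(yu+2\sqrt{\vt_1}\,J(u)\big)$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm_standard}, Stirling's formula, and $b_\la=e^{O(L)}$.

For the second, let $h$ join $y_+$ to $\Omega$. Put $a=\sqrt{\vt_1}$, and use $\sigma_\infty\le e^gJ-gv$ with $e^g=a/\sqrt\tau$. We have $\iint h_\tau=1$ and $\iint h_\tau\log\tau=-\iint(h-y_+)/\tau$. By \eqref{eq_area},
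\begin{align*}
\iint\sigma_\infty(\nabla h)+\log a&\le\iint\Big(\frac a{\sqrt\tau}J(h_y)+\frac y{2\tau}(h_y-\one_{y>0})\Big)\\
&\le\iint\frac a{\sqrt\tau}\,J^*\Big(\frac y{2a\sqrt\tau}\Big)=a^2\int_0^1(J')^2\,du=\frac12.
\end{align*}
The last two steps use \eqref{eq_wulff} and Lemma \ref{lem_dressing}(3). Hence $\mathcal I\ge0$. Since $J$ is strictly concave, equality in the second inequality determines $h_y$, and forces $h(y,\tau)=\sqrt\tau\,\Omega^*(y/\sqrt\tau)$. This function satisfies $h_\tau=aJ(h_y)/\sqrt\tau$, so it gives equality in the first inequality as well. Finally, $\Omega^*$ has area $2a^2\int(J')^2=1$.
\end{proof}

\subsection{Schur and Hall--Littlewood specializations}

If $q=t$, then $\rho=1$ and $\phi=\pi u$. In this case $\sigma$ is the entropy of lozenge tilings, and Theorem \ref{thm_main} is the classical variational principle for skew Schur polynomials. Also $J(u)=\sin(\pi u)/\pi$, so $\sigma_\infty$ is the entropy of standard tableaux found in \cite{Sun}, up to a choice of coordinates.

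No other parameters make the right-hand side of \eqref{eq_MA} constant. Indeed, $\xi=1$ at $u=0$ and $u=1$, so Lemma \ref{lem_dressing}(1) gives $J'(0)=1$ and $J'(1)=-1/\vt_1$. If $\xi$ is constant, then $J''=-\pi^2J$ by Lemma \ref{lem_dressing}(2). This forces $J'(1)=-1$, and hence $q=t$.

Theorem \ref{thm_standard} can also be read as a statement about the $(q,t)$-Kostka polynomials. Taking the coefficient of $x_1\cdots x_n$ in their definition \cite[VI~(8.11)]{Mac} gives
\[
\sum_{\nu\vdash n}f_\nu K_{\nu\la}(q,t)=\frac{f_\la(q,t)}{(1-t)^n}\prod_{c\in\la}\big(1-q^{a_\la(c)}t^{\ell_\la(c)+1}\big),
\]
where $f_\nu$ is the ordinary number of standard tableaux. The product is $e^{O(L)}$, so under the assumptions of Corollary \ref{cor_qrst},
\[
\sum_{\nu\vdash n}f_\nu K_{\nu\la}(q,t)=\frac{\sqrt{n!}}{\big((1-q)(1-t)\big)^{n/2}}\exp\Big(-\frac n2\,\mathcal I(\Omega)+o(n)\Big).
\]
Now let $q=0$ and $t=1/p$, with $p$ a prime power. After multiplication by $p^{\sum(i-1)\la_i}$, the left-hand side counts the complete flags in $\mathbb F_p^n$ fixed by a unipotent matrix of Jordan type $\la$ \cite[III.7]{Mac}. We thus obtain the number of points of a Springer fiber over a fixed finite field, for any limiting shape, up to a factor $e^{o(n)}$.

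\end{document}
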